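\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\ti}[1]{\tilde{#1}}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dbar}{\overline{\partial}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[The Calabi-Yau equation for generic volume forms]{The Calabi-Yau equation on almost K\"ahler four-manifolds for generic volume forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a compact almost K\"ahler four-manifold with $b^+=1$ and arbitrary almost complex structure, we show that the Calabi-Yau equation has a unique smooth solution for an $L^1$-open and dense set of volume forms, and that Donaldson's conjectured a priori estimates hold on this set.
\end{abstract}
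\maketitle

\section{Introduction}

On a compact K\"ahler manifold, each volume form of the correct total mass comes from exactly one K\"ahler metric in a given class. This is Yau's Theorem \cite{Y}. An old problem is to decide how much of it survives when the complex structure is replaced by a non-integrable almost complex structure $J$.

Chu-Tosatti-Weinkove \cite{CTW} solved the equation
$$(\omega+\sqrt{-1}\partial\dbar\vp)^n=e^{F+b}\omega^n$$
on every compact almost Hermitian manifold. The forms obtained in this way are in general not closed, and the constant $b$ is one of the unknowns. The question of Gromov behind their work asked for \emph{symplectic} solutions of the shape $\omega+d(Jd\vp)$, and these do not always exist \cite{De,WZ}.

In dimension four there is an elliptic problem which retains both closedness and compatibility. Let $(M^4,\omega,J)$ be a compact connected almost K\"ahler manifold, so that $\omega$ is a symplectic form compatible with $J$. Write $\mathcal V$ for the set of smooth positive volume forms of total mass $V=\int_M\omega^2$. Given $\sigma\in\mathcal V$, the \emph{Calabi-Yau equation} asks for a symplectic form $\ti\omega$ with
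\begin{equation}\label{cy}
\ti\omega^2=\sigma,\qquad [\ti\omega]=[\omega],\qquad \ti\omega\ \textrm{compatible with } J.
\end{equation}
Donaldson \cite{Do} conjectured that solutions satisfy $C^\infty$ \emph{a priori} estimates. When $b^+(M)=1$ this would give a solution for every $\sigma$.

The conjecture is known when the Nijenhuis tensor is small \cite{W}, under a positive curvature condition \cite{TWY}, and in examples with symmetry such as \cite{TW1}. For general $J$ it has been reduced to various bounds for an ``almost K\"ahler potential'' \cite{W,TWY,TW2,GP}; see also \cite{T}. These bounds remain open. Apart from this, the implicit function theorem solves \eqref{cy} for $\sigma$ close to $\omega^2$ in a H\"older norm.

We prove that, for every $J$, the analogue of Yau's Theorem holds for a generic volume form. Let $h_J^-$ be the dimension of the space of closed $J$-anti-invariant $2$-forms. The natural hypothesis for existence is
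\begin{equation}\label{H}
h_J^-=b^+(M)-1,
\end{equation}
which is automatic when $b^+(M)=1$.

\begin{theorem}\label{main}
Let $(M^4,\omega,J)$ be a compact almost K\"ahler manifold with $b^+(M)=1$, or more generally satisfying \eqref{H}. Let $\mathcal S\subset\mathcal V$ be the set of volume forms for which \eqref{cy} has a smooth solution. Then the solution is unique, and:
\begin{enumerate}
\item[(i)] $\mathcal S$ is open and dense in $\mathcal V$ for the $L^1$ norm.
\item[(ii)] For every $\sigma\in\mathcal V$ and $\ve>0$, some element of $\mathcal S$ is equal to $\sigma$ outside a set of $\sigma$-measure less than $\ve$.
\end{enumerate}
\end{theorem}

Both the openness and the density rest on the following estimates, which need no hypothesis on $b^+$.

\begin{theorem}\label{main2}
Let $(M^4,\omega,J)$ be a compact almost K\"ahler manifold. There is $\ve>0$, depending only on $(M,\omega,J)$, with the following property. If $\ti\omega$ solves \eqref{cy} with $\sigma=e^F\omega^2$ and
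$$\int_M|\sigma-\omega^2|\le\ve,$$
then $\ti\omega$ satisfies $C^\infty$ a priori estimates depending only on $(M,\omega,J)$ and bounds for $F$.
\end{theorem}

Any solution can be taken as the background form in Theorem \ref{main2}. So Donaldson's estimates hold in an $L^1$-neighborhood of each point of $\mathcal S$.

Some comments on these statements are in order.

\medskip
\noindent
1. We do not prove Donaldson's conjecture in full. The radius $\ve$ depends on the background solution, and we cannot exclude that it shrinks to zero along a path of volume forms. Nor do we know that $\mathcal S$ is dense in the $C^\infty$ topology.

\medskip
\noindent
2. The radius $\ve$ does not depend on any bound for $F$. The function $F$ may be arbitrary on a set of small measure, and $J$ may be far from integrable. Theorem \ref{main2} is therefore not a perturbation result in any norm which controls the ellipticity of \eqref{cy}.

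\medskip
\noindent
3. Suppose that $b^+(M)=1$ and that $J$ is only tamed by a symplectic form, as in \cite{Do}. By the recent solution of the tamed-to-compatible problem \cite{O}, together with \cite{LZ}, the taming class contains a compatible form. Hence Theorem \ref{main} applies to every tamed $J$ on such a manifold, for instance on $\mathbb{CP}^2$. Our proofs do not use these two results.

\medskip
\noindent
4. Solvability of \eqref{cy} under \eqref{H} is posed as a question in \cite{WZZZ}, and Theorem \ref{main} answers it for generic data. It is observed in \cite{CTW} that their theorem gives \emph{taming} symplectic forms with $\ti\omega^n\ge e^b\sigma$ for an undetermined constant $b$. In our setting one gets \emph{compatible} forms with $b$ as close to zero as desired (Proposition \ref{sub}).

\medskip
\noindent
{\bf Outline of the proof.} Let $W$ be a closed reference form, close to $\ti\omega$ in a weak norm. As in \cite{W}, we write $\ti\omega-W=d(Jd\vp+a)$. The $1$-form $a$ is the nonlocal error caused by the Nijenhuis tensor. It is an integral of $\ti\omega$ against a kernel of size $|y|^{-2}$, and a direct estimate of this integral diverges logarithmically. However, the leading part of the kernel has nonzero weight under rotation by $J$. In Section \ref{zero} we use this to show that $a$ is small pointwise.

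We have no control of $da$, so the maximum principle is not available. In Section \ref{second} we instead integrate the differential inequality of Tosatti-Weinkove-Yau \cite{TWY}, which removes the derivative from $a$. This gives an $L^5$ bound for the trace of $\ti\omega$, and then a uniform bound.

To reach a distant volume form we need reference forms along the way. In Section \ref{approx} we construct them by smoothing a weak solution obtained from convex duality, and the main task is to show that this current has no Lelong numbers. In Section \ref{complete} we run the continuity method along these reference forms.

\section{Basic results and notation}\label{basic}

Let $g$ be the metric of $(\omega,J)$, let $dV=\omega^2/2$, and set $(J\alpha)(X)=-\alpha(JX)$ on $1$-forms. We split a real $2$-form as $W=W^{1,1}+W^-$, with $W^-$ anti-invariant, and define $\tr W$ by $W\wedge\omega=(\tr W)\,dV$. The self-dual part of $W$ is $\frac12(\tr W)\omega+W^-$, and
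$$W\wedge W'=W^{1,1}\wedge W'^{\,1,1}+\langle W^-,W'^-\rangle\,dV.$$
For a function $f$ we have $\tr(dJdf)=\Delta f$, and
\begin{equation}\label{nij}
(dJdf)^-(X,Y)=-\tfrac12\,df\big(JN(X,Y)\big),
\end{equation}
where $N(X,Y)=[JX,JY]-[X,Y]-J[JX,Y]-J[X,JY]$. Recall that $N(JX,Y)=-JN(X,Y)$.

The letters $C,c$ denote positive constants depending only on $(M,\omega,J)$, unless we say otherwise. Let $e_W(y)$ be the distance from $W(y)$ to the cone of semipositive $(1,1)$ forms, and put
\begin{gather*}
\nu_W(x,r)=\frac1{r^2}\int_{B_r(x)}|W|\,dV,\qquad \nu_W(R)=\sup_{x\in M,\ r\le R}\nu_W(x,r),\\
E_W=\sup_{x\in M}\int_M\frac{e_W(y)}{d(x,y)^3}\,dV(y),\qquad \|W\|_*=\sup_{\|\Xi\|_{C^1}\le1}\int_MW\wedge\Xi .
\end{gather*}
For a positive current $T$ we define $\nu_T$ in the same way from its mass measure $|T|$.

Near a point $x$ we use normal coordinates $y\in\mathbb C^2$ in which $(\omega,J)$ agrees at $y=0$ with the standard pair $(\omega_0,J_0)$. We write $dd^c=dJ_0d$ and $B_r=B_r(x)$. Since $J-J_0=O(|y|)$, we have
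\begin{equation}\label{freeze}
\begin{split}
W\wedge P&\ge-C|P|\,(|y||W|+e_W)\,dV\quad\textrm{if $P$ is semipositive of $J_0$-type }(1,1),\\
|W\wedge S|&\le C|S|\,(|y||W|+e_W)\,dV\qquad\textrm{if $S$ is of $J_0$-type }(2,0)+(0,2).
\end{split}
\end{equation}
Also $W\wedge\omega_0\ge(c|W|-Ce_W)\,dV$ for $|y|$ small.

The first lemma is a version of Lelong's monotonicity formula. The test function is essentially due to Chirka, and it is used for a similar purpose in \cite{O}.

\begin{lemma}\label{mono}
There are constants $K$ and $R_0<1$ such that the following holds. Let $0<r\le R\le R_0$, $\rho=(|y|^2+r^2)^{1/2}$ and $\psi_r=\log\rho+K\rho$. Every smooth closed $2$-form $W$ satisfies, on $B_{3R_0}$,
\begin{equation}\label{pointwise}
W\wedge dJd\psi_r\ge\frac12|W\wedge dd^c\log\rho|+\Big(c\Big(\frac{r^2}{\rho^4}+\frac1\rho\Big)|W|-\frac{Ce_W}{\rho^2}\Big)dV.
\end{equation}
Moreover,
\begin{equation}\label{lelong}
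\nu_W(x,r)+\int_{B_R}\big|W\wedge dd^c\log|y|\big|+\int_{B_R}\frac{|W|}{|y|}\,dV\le C\big(\nu_W(x,2R)+E_W\big).
\end{equation}
A closed positive $(1,1)$ current $T$ satisfies $\nu_T(x,r)\le C\nu_T(x,2R)$.
\end{lemma}

\begin{proof}
We have
$$dd^c\log\rho\ge\frac{2r^2}{\rho^4}\,\omega_0,\qquad dd^c\rho\ge\frac{\omega_0}{\rho},\qquad |dJd\psi_r-dd^c\psi_r|\le C\Big(\frac1\rho+K\Big).$$
By \eqref{freeze}, the quantity $X=W\wedge dd^c\log\rho/dV$ satisfies $X\ge Y-D$, where $Y=cr^2\rho^{-4}|W|$ and $D=C(\rho^{-1}|W|+\rho^{-2}e_W)$. Hence $X\ge\frac12(|X|+Y-3D)$. The term $K\,dd^c\rho$ contributes at least $K(c\rho^{-1}-C)|W|-CK\rho^{-1}e_W$. Choosing $K$ large and then $R_0$ small gives \eqref{pointwise}.

Let $\chi$ be a standard cutoff equal to $1$ on $B_R$ and supported in $B_{2R}$. The form $dJd(\chi(\psi_r-\log R))$ is exact, and is $O(R^{-2})$ outside $B_R$. By Stokes' Theorem,
$$\int_{B_R}W\wedge dJd\psi_r\le C\nu_W(x,2R).$$
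With \eqref{pointwise} this bounds the first term of \eqref{lelong}. Letting $r\to0$ and using Fatou's Lemma bounds the other two. The same argument applies to $T$, with $e_T=0$.
\end{proof}

Next we give a quantitative form of the usual uniqueness argument.

\begin{lemma}\label{stab}
Let $W\in[\omega]$ be a smooth closed form with $h:=W^{1,1}\ge m\omega$, where $0<m\le1$. Let $\ti\omega\in[\omega]$ be a compatible symplectic form, and set $\epsilon=\int_M|\ti\omega^2-h^2|$. Then
$$\|\ti\omega-W\|_{L^1}\le Cm^{-1}(\epsilon+\sqrt\epsilon).$$
In particular \eqref{cy} has at most one solution.
\end{lemma}

\begin{proof}
First, $\int|W^-|^2dV=\int(\ti\omega^2-h^2)\le\epsilon$. Let $\mu_1,\mu_2$ be the eigenvalues of $\ti\omega$ with respect to $h$. Since $\int\ti\omega\wedge h=\int\ti\omega\wedge W=\int\ti\omega^2$, we have
$$\int_M(\mu_1+\mu_2-2)\,h^2=2\int_M(\ti\omega^2-h^2)\le2\epsilon.$$
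The inequality $\sqrt{\mu_1}+\sqrt{\mu_2}\ge2(\mu_1\mu_2)^{1/4}$ gives
$$\sum_i(\sqrt{\mu_i}-1)^2\le(\mu_1+\mu_2-2)+4|1-\mu_1\mu_2|.$$
Thus $\int\sum_i(\sqrt{\mu_i}-1)^2h^2\le6\epsilon$. By Cauchy-Schwarz, $\int\sum_i|\mu_i-1|\,h^2\le C(\epsilon+\sqrt\epsilon)$. Finally, $h\ge m\omega$ implies $|\ti\omega-h|\,dV\le Cm^{-1}\sum_i|\mu_i-1|\,h^2$.
\end{proof}

\section{Zero order estimate}\label{zero}

Let $G$ be the Green operator of the Hodge Laplacian. On functions its kernel satisfies $c\,d(x,y)^{-2}-C\le G(x,y)\le C\,d(x,y)^{-2}$.

\begin{proposition}\label{potential}
Let $W\in[\omega]$ be a smooth closed form, let $\ti\omega\in[\omega]$ be a compatible symplectic form, and let $0<R\le R_0$. Put $\vp=-G\tr(\ti\omega-W)$. There is a $1$-form $a$ with
$$\ti\omega-W=d(Jd\vp+a)$$
and with the following property. If
$$\kappa\ge\nu_W(3R)+E_W+C_R\|\ti\omega-W\|_*,$$
then
$$|a|\le C_1\kappa,\qquad\vp\le C',\qquad\int_Me^{-\vp/(C_1\kappa)}\,dV\le C'.$$
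Here $C_1$ depends only on $(M,\omega,J)$, while $C_R$ depends also on $R$, and $C'$ also on $R$, $\kappa$ and $\sup|W|$.
\end{proposition}

The bound on $a$ comes from the following cancellation.

\begin{lemma}\label{cancel}
Let $p$ be a complex quadratic form on $\mathbb C^2$ with $|p(y)|\le|y|^2$. Let $\chi$ be a cutoff supported in $B_R$, equal to $1$ on $B_{R/2}$, with $|d\chi|\le C/R$. Then every smooth closed $2$-form $W$ satisfies
$$\Big|\int\chi\,\frac{p(y)}{|y|^4}\,\omega_0\wedge W\Big|\le C\big(\nu_W(x,2R)+E_W\big).$$
\end{lemma}

\begin{proof}
In this proof, types and the operators $\partial,\dbar$ refer to $J_0$. Let $\Xi=p|y|^{-4}\omega_0$ and $Z=\sum y_j\,\partial/\partial y_j$. On $\mathbb C^2\setminus\{0\}$ we have $L_Z\Xi=\Xi$ and $L_{\bar Z}\Xi=-\Xi$.

Since $Z$ is holomorphic, $\iota_Z$ anticommutes with $\dbar$, and $L_Z=\partial\iota_Z+\iota_Z\partial$. Set $\Xi_1=\iota_Z\partial\Xi$ and $\Xi_2=-\iota_{\bar Z}\dbar\Xi_1$. These are $(1,1)$ forms with the same homogeneity as $\Xi$, so
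$$\Xi=\partial\iota_Z\Xi+\Xi_1,\qquad\Xi_1=-\dbar\iota_{\bar Z}\Xi_1+\Xi_2.$$
Clearly $\iota_{\bar Z}\Xi_2=0$. Also $\iota_Z\Xi_2=-\iota_{\bar Z}\dbar\iota_Z\Xi_1=0$. Hence $\Xi_2=k\,dd^c\log|y|$ for a function $k$ which is scale invariant, and therefore bounded. With $\gamma=\iota_Z\Xi-\iota_{\bar Z}\Xi_1$ we obtain
$$\Xi=d\gamma+k\,dd^c\log|y|+S,$$
where $|\gamma|\le C|y|^{-1}$, and $S$ is of type $(2,0)+(0,2)$ with $|S|\le C|y|^{-2}$.

Now wedge with $\chi W$ and integrate. There is no boundary contribution at the origin, so the first term equals $-\int d\chi\wedge\gamma\wedge W$. This is at most $C\nu_W(x,2R)$ in absolute value. The other two terms are controlled by \eqref{lelong} and \eqref{freeze}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{potential}]
An exact $2$-form $Y$ with self-dual part $Y^+$ satisfies $Y=dGd^*Y=2dGd^*Y^+$. Let $X=\ti\omega-W$, and apply this to $Y=X-dJd\vp$. This form has zero trace, so $Y^+=Y^-=-W^--(dJd\vp)^-$, where the superscript $-$ denotes the anti-invariant part as always. We get $X=d(Jd\vp+a)$ with
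$$a=-2Gd^*W^-+\mathcal A(\tr X),\qquad\mathcal Af:=2Gd^*(dJdGf)^-.$$
The kernel of $Gd^*$ is $O(d(x,y)^{-3})$ and $|W^-|\le e_W$. So the first term is bounded by $CE_W$.

By \eqref{nij}, $\mathcal A$ is a classical pseudodifferential operator of order $-2$. Evaluated on a tangent vector $v$, its principal symbol is a constant multiple of
$$\frac{q(\xi)}{|\xi|^4},\qquad q(\xi)=\langle\xi,JN(\xi,v)\rangle .$$
We have $q(J\xi)=-q(\xi)$. Thus $q$ is the real part of a complex quadratic form, and in particular it is harmonic. The Fourier transform of $q(\xi)|\xi|^{-4}$ on $\mathbb R^4$ is then a constant multiple of $q(y)|y|^{-4}$. By the kernel expansion for classical operators \cite[Chapter 7]{Ta}, each component of the kernel of $\mathcal A$ has the form
\begin{equation}\label{kernel}
\frac{\operatorname{Re}p(y)}{|y|^4}+O(|y|^{-1})
\end{equation}
in normal coordinates at $x$, uniformly in $x$. Here $p$ is a bounded complex quadratic form.

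Pairing $X$ with $\omega$ times a cutoff supported in $B_{3R}$ gives
\begin{equation}\label{nuk}
\nu_{\ti\omega}(x,2R)\le C\kappa,
\end{equation}
provided $C_R$ is large enough. Now split the kernel of $\mathcal A$ using the cutoff $\chi$ of Lemma \ref{cancel}. The part away from $x$ is bounded in $C^1$ in terms of $R$, so it contributes at most $C_R\|X\|_*$. We treat the part near $x$ for $W$ and $\ti\omega$ separately. Lemma \ref{cancel} handles the leading term of \eqref{kernel}. The remainder, and the difference between $\omega$ and $\omega_0$, are handled by the third term of \eqref{lelong}. Since $E_{\ti\omega}=0$, we conclude from \eqref{nuk} that $|a|\le C\kappa$.

It remains to estimate $\vp=G\tr W-Gu$, where $u=\tr\ti\omega>0$. Since $\int u\,dV=V$, we have $\vp\le C'$. In the other direction,
$$-\vp(x)\le C'+C\sum_{j\ge0}\nu_{\ti\omega}(x,2^{-j}R).$$
By \eqref{lelong} and \eqref{nuk}, the $j$th term is at most $C\min(\kappa,4^{-j}\mathcal Mu(x))$, where $\mathcal M$ is the Hardy-Littlewood maximal function. Summing as in \cite{A},
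$$-\vp\le C'+C\kappa\log(1+\mathcal Mu).$$
For $C_1$ large this gives $e^{-\vp/(C_1\kappa)}\le C'(1+\mathcal Mu)^{1/2}$. The integral of the right hand side is bounded by the weak $(1,1)$ inequality.
\end{proof}

\section{Second order estimate}\label{second}

Let $\ti\omega\in[\omega]$ be a compatible symplectic form with $\ti\omega^2=e^F\omega^2$. Write $\ti g$, $\ti\Delta$ and $d\ti V=\ti\omega^2/2$ for its metric, Laplacian and volume form. Put $u=\tr\ti\omega$ and $w=e^{-F}u$, so that
$$w\,d\ti V=u\,dV=\ti\omega\wedge\omega,\qquad\ti\Delta f\,d\ti V=\ti\omega\wedge dJdf.$$
Note that $u\ge2e^{F/2}$. Every $1$-form satisfies $|\alpha|_g^2\le u|\alpha|^2_{\ti g}$ and $|\alpha|^2_{\ti g}\le w|\alpha|_g^2$.

We use two results of Tosatti-Weinkove-Yau. The first is the inequality behind their second order estimate \cite[Section 3]{TWY}:
\begin{equation}\label{twy}
\ti\Delta\log u\ge-C_0w-C'.
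\end{equation}
Here $C_0$ depends only on $(M,\omega,J)$, and $C'$ depends also on $\|F\|_{C^2}$. The second is \cite[Theorem 1]{TWY}. It gives $C^\infty$ bounds for $\ti\omega$ in terms of bounds for $F$ and for $\int e^{-\psi}dV$, where $\ti\Delta\psi=4-2w$ and $\sup\psi=0$. If $u$ is bounded then $\ti g$ is uniformly equivalent to $g$, and $\psi$ is bounded by the De Giorgi-Moser estimates. So a bound on $u$ implies all the higher order estimates.

Set $c_0=(8C_1(C_0+2))^{-1}$. For $0<m\le1$ and $0<R\le R_0$, call a smooth closed form $W\in[\omega]$ \emph{$(m,R)$-admissible} if
$$W^{1,1}\ge m\omega,\qquad\nu_W(3R)+E_W\le c_0m.$$
Every compatible symplectic form in $[\omega]$ is admissible for some $(m,R)$.

\begin{proposition}\label{criterion}
Given $(m,R)$ there is $\eta>0$ with the following property. If $W$ is $(m,R)$-admissible and $\|\ti\omega-W\|_*\le\eta$, then $\ti\omega$ satisfies $C^\infty$ estimates depending only on $(M,\omega,J)$, $m$, $R$, $\sup|W|$ and bounds for $F$.
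\end{proposition}

\begin{proof}
In this proof $C'$ may depend on all the listed quantities. Take $\eta=c_0m/C_R$, and apply Proposition \ref{potential} with $\kappa=2c_0m$. Put $A=(C_0+2)/m$, so that $C_1\kappa=1/(4A)$. Then
\begin{equation}\label{input}
A|a|_g\le1,\qquad\vp\le C',\qquad\int_Me^{-4A\vp}\,dV\le C'.
\end{equation}
Since $\ti\omega$ is of type $(1,1)$,
$$-\ti\Delta\vp\,d\ti V=\ti\omega\wedge(W-\ti\omega+da)\ge(mw-2)\,d\ti V+\ti\omega\wedge da.$$
By \eqref{twy}, the quantity $Q=\log u-A\vp$ therefore satisfies
$$\ti\Delta Q\,d\ti V\ge(2w-C')\,d\ti V+A\,\ti\omega\wedge da.$$
Multiply by $e^{4Q}$ and integrate by parts on both sides. As $d\ti\omega=0$, we get
$$\int_Me^{4Q}\big(4|dQ|^2_{\ti g}+2w\big)\,d\ti V\le\int_Me^{4Q}\big(C'+4A|dQ|_{\ti g}|a|_{\ti g}\big)\,d\ti V.$$
By \eqref{input}, $4A|dQ|_{\ti g}|a|_{\ti g}\le4|dQ|^2_{\ti g}+w$. Hence
$$\int_Mu^5e^{-4A\vp}\,dV\le C'\int_Mu^4e^{-4A\vp}\,dV.$$
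Young's inequality and \eqref{input} now give $\int u^5dV\le C'$.

We pass to a uniform bound by Moser iteration; compare \cite{BD} in the integrable case. For $p\ge5$, multiply \eqref{twy} by $u^{p-1}$ and integrate. Since $u$ is bounded below, this gives
$$(p-1)\int_Mu^{p-1}|d\log u|^2_{\ti g}\,d\ti V\le C'\int_Mu^p\,dV.$$
The function $f=u^{(p-2)/2}$ satisfies $|df|_g^2\le p^2u^{p-1}|d\log u|^2_{\ti g}$. So the Sobolev inequality for $g$ yields
$$\Big(\int_Mu^{2p-4}\,dV\Big)^{1/2}\le C'p\int_Mu^p\,dV.$$
Iterating with $p=4+2^k$ for $k\ge0$, we obtain $\sup u\le C'\int u^5dV\le C'$.
\end{proof}

\section{Approximate solutions}\label{approx}

In this section we assume \eqref{H} and fix $\sigma\in\mathcal V$. Constants may now depend on $\sigma$.

\begin{proposition}\label{family}
There are smooth closed forms $T_\delta\in[\omega]$ such that, as $\delta\to0$:
\begin{enumerate}
\item[(a)] $T_\delta^{1,1}\ge-o(1)\,\omega$, $\ E_{T_\delta}\to0$ and $\|T_\delta^-\|_{L^2}\to0$;
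\item[(b)] $\limsup_{\delta\to0}\nu_{T_\delta}(R)$ tends to zero with $R$;
\item[(c)] $T_\delta$ converges almost everywhere to a semipositive $(1,1)$ form whose square is at least $\sigma$.
\end{enumerate}
\end{proposition}

We first produce a weak solution. Combining duality with the Hodge index inequality in this way goes back to \cite{HL,Bu,La} for complex surfaces.

\begin{lemma}\label{weak}
There is a closed positive $(1,1)$ current $T\in[\omega]$ whose absolutely continuous part satisfies $T_{ac}^2\ge\sigma$ almost everywhere.
\end{lemma}

\begin{proof}
Let $\mathcal C$ be the open cone of continuous $2$-forms $\Xi$ with $\Xi^{1,1}>0$. The functional
$$\Lambda(\Xi)=\int_M\sqrt{\sigma\cdot(\Xi^{1,1})^2}$$
is continuous and concave on $\mathcal C$. We claim that $\Lambda(Z)\le\int Z\wedge\omega$ for every smooth closed $Z\in\mathcal C$.

Adding a closed anti-invariant form to $Z$ changes neither side. So we may assume that $[Z]$ is orthogonal to all such forms. By \eqref{H}, the intersection form on this orthogonal complement is Lorentzian, and the complement contains $[\omega]$. We have $\int Z\wedge\omega>0$ and $\int Z^2\ge\int(Z^{1,1})^2>0$. The reverse Cauchy-Schwarz inequality gives
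$$\int_MZ\wedge\omega\ge\Big(V\int_M(Z^{1,1})^2\Big)^{1/2}\ge\Lambda(Z),$$
which proves the claim.

Thus the open convex set $\{(\Xi,t):\Xi\in\mathcal C,\ t<\Lambda(\Xi)\}$ misses the linear subspace $\{(Z,\int Z\wedge\omega):Z\textrm{ smooth and closed}\}$. By Hahn-Banach, some continuous functional $(\Xi,t)\mapsto T(\Xi)-\lambda t$ is positive on the set and vanishes on the subspace. Letting $t\to-\infty$ shows that $\lambda\ge0$, and taking $\Xi=Z=\omega$ shows that $\lambda\ne0$. We normalize $\lambda=1$.

Then $T$ is a closed current in $[\omega]$, and $T\ge\Lambda\ge0$ on $\mathcal C$. The cone $\mathcal C$ is stable under adding anti-invariant forms, so $T$ is positive of type $(1,1)$. For each continuous $(1,1)$ form $\Theta>0$ we get $T\wedge\Theta\ge\sqrt{\sigma\cdot\Theta^2}$ as measures. Passing to absolutely continuous parts, and letting $\Theta$ run over a countable dense set, we find $T_{ac}^2\ge\sigma$.
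\end{proof}

We now smooth $T$. Embed $M$ in some $\mathbb R^N$, and let $\pi$ be the nearest point retraction. For small $z\in\mathbb R^N$ the map $\Phi_z(x)=\pi(x+z)$ is a diffeomorphism of $M$. Define
$$T_\delta=\int\Phi_{\delta z}^*T\;\vartheta(z)\,dz,\qquad U=\tr T_\delta,$$
where $\vartheta$ is a smooth probability density supported in the unit ball. Since $z\mapsto\Phi_z(x)$ is a submersion, $T_\delta$ is smooth. It is closed and lies in $[\omega]$. It converges to $T$ weakly, and to $T_{ac}$ almost everywhere. This gives (c).

The differential $L$ of $\Phi_{\delta z}$ is within $O(\delta)$ of a unitary map, so $D=LJ-JL=O(\delta)$. If $P$ is a semipositive $(1,1)$ form, then Cauchy-Schwarz gives
$$P(Lv,LJv)=P(Lv,JLv)+P(Lv,Dv)\ge-C\delta^2|P||v|^2.$$
We also have $|(L^*P)^-|\le C\delta|P|$ and $\tr L^*P\ge c|P|$. Averaging over $z$,
\begin{equation}\label{moll}
|T_\delta|\le CU,\qquad|T_\delta^-|\le C\delta U,\qquad T_\delta^{1,1}\ge-C\delta^2U\omega.
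\end{equation}
For a suitable constant $C_2$ and all $r\ge C_2\delta$, the definition also gives
\begin{equation}\label{moll2}
\delta^2U(x)\le C\nu_T(x,C_2\delta),\qquad c\,|T|(B_{r/2}(x))\le\int_{B_r(x)}U\,dV\le C|T|(B_{2r}(x)).
\end{equation}
Hence $\nu_{T_\delta}(r)\le C\nu_T(2r)$ for such $r$, and this is bounded by Lemma \ref{mono}. Since $e_{T_\delta}\le C\delta U$, a sum over dyadic annuli shows that
\begin{equation}\label{moll3}
E_{T_\delta}\le C\big(\nu_T(C\sqrt\delta)+\sqrt\delta\big),\qquad\|T_\delta^-\|^2_{L^2}\le C\nu_T(C_2\delta).
\end{equation}
So (a) and (b), and with them Proposition \ref{family}, follow from the next lemma. It is an analogue of the fact that K\"ahler potentials of full Monge-Amp\`ere mass have no Lelong numbers \cite{GZ}.

\begin{lemma}\label{nolelong}
For small $r$ we have $\nu_T(r)\le C\big(\log\frac1r\big)^{-1/4}$.
\end{lemma}

\begin{proof}
Apply Proposition \ref{potential} to $\ti\omega=\omega$ and $W=T_\delta$, with $R=R_0$. By \eqref{moll2} and \eqref{moll3} we may take $\kappa$ independent of $\delta$. This gives
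$$\omega-T_\delta=d(Jdv+a),\qquad v=GU,\qquad|a|\le C.$$
Note that $\int|v|\,dV\le C$ and $-\Delta v=U-2$.

We bound $v(z)$ from below by summing over dyadic radii between $4r$ and $R_0$. Using \eqref{moll2} and Lemma \ref{mono},
\begin{equation}\label{vlow}
v(z)\ge c\,\nu_T(z,r)\log\frac1r-C\qquad\textrm{for }C_2\delta\le r\le R_0.
\end{equation}
Fix $s\ge1$ and a small $r$. Below, $o(1)$ denotes a quantity which tends to zero as $\delta\to0$ with $s$ and $r$ fixed. By \eqref{moll2} and \eqref{vlow},
\begin{equation}\label{small}
\sup_{\{v\le2s\}}\delta^2U=o(1).
\end{equation}
Let $f=\min(1,(v/s-1)_+)$ and $\mathcal L=\{s<v<2s\}$. Then $df=s^{-1}dv$ on $\mathcal L$, and $df=0$ almost everywhere else. We have
\begin{equation}\label{layer}
\int_{\mathcal L}|dv|^2dV=s\int_Mf\,(U-2)\,dV\le Cs.
\end{equation}
Write $T_\delta=P+S$, where $P=T_\delta^{1,1}+C\delta^2U\omega\ge0$. Then $|S|\le C\delta U$, so $\int_{\mathcal L}|S|^2dV=o(1)$ by \eqref{small}. Put
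$$I=\int_{\mathcal L}dv\wedge Jdv\wedge P\ge0.$$

\medskip
\noindent
{\bf Step 1.} We show that
\begin{equation}\label{step1}
I\le C+o(1),\qquad\int_MfU\,dV\le\frac Cs+o(1).
\end{equation}
By \eqref{moll} we have $T_\delta^2\ge-C\delta^2U^2dV$. So by \eqref{small}, the negative part of $T_\delta^2$ has integral $o(1)$ over $\{v\le2s\}$. Together with (c) and dominated convergence, this gives
$$\int_M(1-f)\,T_\delta^2\ge\int_M(1-f)\,\sigma-o(1).$$
Both $T_\delta^2$ and $\sigma$ have total mass $V$. Therefore
$$\int_Mf\,T_\delta^2\le\int_Mf\sigma+o(1)\le\frac Cs+o(1).$$
Integrating $f\,T_\delta\wedge(\omega-T_\delta)$ by parts, we get
$$\int_MfU\,dV+\frac1s\int_{\mathcal L}dv\wedge Jdv\wedge T_\delta=\int_Mf\,T_\delta^2-\frac1s\int_{\mathcal L}dv\wedge a\wedge T_\delta .$$
In both integrals over $\mathcal L$ we may replace $T_\delta$ by $P$, with error $o(1)$. For the first, use \eqref{small}, \eqref{layer} and the fact that $dv\wedge Jdv$ is of type $(1,1)$. For the second, use \eqref{layer} and the $L^2$ bound for $S$. Cauchy-Schwarz with respect to $P$ then gives
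$$\int_MfU\,dV+\frac Is\le\frac{C+C\sqrt I}{s}+o(1),$$
and \eqref{step1} follows.

\medskip
\noindent
{\bf Step 2.} Fix $x\in M$, and put $\nu=\nu_T(x,r)$ and $\ell=\log\frac1r$. We may assume that $\nu\ell$ exceeds a large constant, since otherwise $\nu\le C/\ell$.

Every $z\in B_r(x)$ has $\nu_T(z,2r)\ge\nu/4$. By \eqref{vlow} we can therefore choose $s=c\nu\ell\ge1$ so that $f=1$ on $B_r(x)$ for all small $\delta$.

Let $\psi_r$ be as in Lemma \ref{mono}. Let $\chi$ be a cutoff equal to $1$ on $B_{R_0}$ and supported in $B_{2R_0}$. Since $\int e_{T_\delta}dV\le C\delta$, inequality \eqref{pointwise} gives
$$c\nu-o(1)\le\int_M\chi f\,T_\delta\wedge dJd\psi_r=-\int_M(\chi\,df+f\,d\chi)\wedge Jd\psi_r\wedge T_\delta.$$
The term containing $d\chi$ is at most $C\int fU\,dV$. In the other term we again replace $T_\delta$ by $P$, with error $o(1)$. Since $\nu_{T_\delta}$ is bounded, $\int\chi^2|d\psi_r|^2U\,dV\le C\ell$. So this term is at most $Cs^{-1}\sqrt{I\ell}+o(1)$.

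Using \eqref{step1} and letting $\delta\to0$, we conclude that $\nu\le C\sqrt\ell/s$. As $s=c\nu\ell$, this says that $\nu^2\le C\ell^{-1/2}$.
\end{proof}

\section{Completion of the proofs of the main theorems}\label{complete}

\begin{proof}[Proof of Theorem \ref{main2}]
The form $\omega$ is $(1,R)$-admissible for small $R$. By Lemma \ref{stab},
$$\|\ti\omega-\omega\|_*\le C\|\ti\omega-\omega\|_{L^1}\le C(\ve+\sqrt\ve).$$
For $\ve$ small, Proposition \ref{criterion} applies with $W=\omega$.
\end{proof}

From now on we assume \eqref{H}. We shall use the continuity method several times, always in the following form.

\begin{lemma}\label{cont}
Given $m,m'\in(0,1]$ and $R\le R_0$, there is $\epsilon>0$ with the following property. Let $\sigma_s$ be a smooth path in $\mathcal V$, parametrized by a compact interval and starting in $\mathcal S$. Suppose that for each $s$ there are smooth closed forms $W_s,W'_s\in[\omega]$ such that:
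\begin{itemize}
\item the $W_s$ are $(m,R)$-admissible and uniformly bounded;
\item $h_s:=(W_s')^{1,1}\ge m'\omega$;
\item $\|W_s-W_s'\|_*\le\epsilon$ and $\int_M|\sigma_s-h_s^2|\le\epsilon$.
\end{itemize}
Then the whole path lies in $\mathcal S$.
\end{lemma}

\begin{proof}
Let $\ti\omega_s$ solve \eqref{cy} for $\sigma_s$. By Lemma \ref{stab}, $\|\ti\omega_s-W_s\|_*\le\epsilon+C(\epsilon+\sqrt\epsilon)/m'$. For $\epsilon$ small, Proposition \ref{criterion} bounds $\ti\omega_s$ in $C^\infty$, uniformly in $s$. So the set of $s$ with $\sigma_s\in\mathcal S$ is closed.

Openness is standard \cite{Do,W}, and we recall the reason. At a solution $\omega_1$, consider the map
$$\alpha\mapsto\big((\omega_1+d\alpha)^2-\omega_1^2,\ (d\alpha)^-\big)$$
on coexact $1$-forms for the metric of $\omega_1$, in H\"older spaces. Its first component has integral zero, and its second is orthogonal to the closed anti-invariant forms. Its linearization at zero is equivalent to $d^+$. By \eqref{H}, the harmonic self-dual forms are spanned by $\omega_1$ and the closed anti-invariant forms. So the linearization is an isomorphism onto the space of such pairs. The inverse function theorem and elliptic regularity finish the proof.
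\end{proof}

\begin{proposition}\label{sub}
For every $\sigma\in\mathcal V$ and $t\in(0,1)$, there is a compatible symplectic form $\omega_1\in[\omega]$ with $\omega_1^2\ge(1-t)\sigma$ everywhere.
\end{proposition}

\begin{proof}
Let $T_\delta$ be given by Proposition \ref{family}. Put $\tau=t/3$, $m=m'=\tau/2$ and
$$W_s=(1-s)\omega+sT_\delta,\qquad0\le s\le1-\tau.$$
Note that $e_{W_s}\le e_{T_\delta}$. By (a) and (b), we can fix $R$ so that all the $W_s$ are $(m,R)$-admissible for all small $\delta$. Then $\sigma_s=W_s^2$ belongs to $\mathcal V$, and $\sigma_0=\omega^2$. Moreover,
$$\int_M\big|\sigma_s-(W_s^{1,1})^2\big|\le\|T_\delta^-\|^2_{L^2}\to0.$$
For small $\delta$, Lemma \ref{cont} applies with $W_s'=W_s$. Hence $\sigma':=W_{1-\tau}^2$ lies in $\mathcal S$.

By (c) and dominated convergence, $\int\big((1-\tau)^2\sigma-\sigma'\big)_+\to0$ as $\delta\to0$. Take a regularized maximum of $\sigma'$ and $(1-\tau)^2\sigma$, and rescale it to have mass $V$. For small $\delta$ this gives $\sigma''\in\mathcal V$ with
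$$\sigma''\ge(1-\tau)^3\sigma\ge(1-t)\sigma,\qquad\|\sigma''-\sigma'\|_{L^1}=o(1).$$
The number $\epsilon$ in Lemma \ref{cont} does not depend on $\delta$. So for small $\delta$ the lemma applies to the segment from $\sigma'$ to $\sigma''$, with both reference forms equal to $W_{1-\tau}$. Thus $\sigma''\in\mathcal S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Uniqueness is contained in Lemma \ref{stab}.

To prove openness, let $\omega_1^2\in\mathcal S$, and let $\sigma\in\mathcal V$ be close to $\omega_1^2$ in $L^1$. Apply Lemma \ref{cont} to the segment from $\omega_1^2$ to $\sigma$, with $W_s=W_s'=\omega_1$. It shows that $\sigma\in\mathcal S$.

Two elements of $\mathcal V$ which agree outside a set of $\sigma$-measure less than $\ve$, one of them being $\sigma$, are at $L^1$ distance at most $2\ve$. So density follows from (ii), which we now prove by a one-dimensional oscillation.

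Fix $t\in(0,1/4)$, and take $\omega_1$ as in Proposition \ref{sub}. The function $f=\sigma/\omega_1^2-1$ satisfies $-1<f\le t/(1-t)$. Let $\xi$ be a Morse function on $M$. Choose $\chi:M\to[0,1]$ vanishing near the critical points of $\xi$ and equal to $1$ on a compact set $Z$ with $\int_{M\setminus Z}\sigma<t$.

Next choose a smooth function $\theta$ on $\mathbb R/\mathbb Z$ of mean zero, such that $-\frac1{2t}\le\theta\le1$ and $\theta=1$ on an interval $\mathcal I$ of length $1-2t$. Then $1+\chi(x)f(x)\theta(\cdot)$ has a positive lower bound on $M\times\mathbb R/\mathbb Z$. Let $\zeta$ be periodic with $\zeta''=\theta$, and define
$$\beta=\frac{\chi f\,\omega_1^2}{2\,\omega_1\wedge d\xi\wedge Jd\xi},\qquad W'_s=\omega_1+\frac s{k^2}\,dJd\big(\beta\,\zeta(k\xi)\big),\qquad0\le s\le1.$$
As $k\to\infty$ we have $\|W_s'-\omega_1\|_*=O(1/k)$. Also, uniformly on $M$,
$$W_s'=P_s+O(1/k),\qquad P_s=\omega_1+s\beta\,\theta(k\xi)\,d\xi\wedge Jd\xi.$$
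The $(1,1)$ form $P_s$ has eigenvalues $1$ and $1+s\chi f\theta(k\xi)$ with respect to $\omega_1$. Hence $(W_s')^{1,1}\ge m'\omega$ for large $k$, with $m'$ independent of $k$ and $s$. Furthermore $P_s^2$ is affine in $s$, and
$$P_1^2=\sigma\qquad\textrm{on }Z_k=Z\cap\{k\xi\in\mathcal I\ \mathrm{mod}\ \mathbb Z\}.$$

We have $\int P_1^2=V+O(1/k)$. Adding to $P_1^2$ an $O(1/k)$ multiple of a fixed bump form supported outside $Z$, we obtain $\hat\sigma_k\in\mathcal V$ equal to $\sigma$ on $Z_k$. The path $\sigma_s=(1-s)\omega_1^2+s\hat\sigma_k$ satisfies
$$\int_M\big|\sigma_s-((W_s')^{1,1})^2\big|=O(1/k).$$
For large $k$, Lemma \ref{cont} applies with $W_s=\omega_1$. So $\hat\sigma_k\in\mathcal S$.

Finally, the push-forward of $\sigma$ by $\xi$ is absolutely continuous. Hence the $\sigma$-measure of $\{k\xi\notin\mathcal I\ \mathrm{mod}\ \mathbb Z\}$ tends to $2tV$. For large $k$ the complement of $Z_k$ has $\sigma$-measure less than $t(1+3V)$. Since $t$ is arbitrary, this proves (ii).
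\end{proof}

\end{document}
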